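\documentclass[11pt, a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\US}{\mathbb{S}^2}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}_{\mu}(\US)}
\newcommand{\Rot}{\operatorname{Rot}(\US)}
\newcommand{\Mob}{\operatorname{M\ddot{o}b}(\US)}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\nrm}[1]{\|#1\|}
\newcommand{\cl}[1]{\overline{#1}}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\numberwithin{claim}{defi}

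\title{On groups of pseudo-rotations of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a group of smooth area preserving diffeomorphisms of the 2-sphere whose nontrivial elements have exactly two fixed points either is smoothly conjugate to a group of rotations or has an abelian subgroup of index at most two. We deduce that any other group without elements of positive topological entropy has a first integral. In the real-analytic case, a group without such elements is virtually abelian or conjugate to a group of rotations. This establishes, on the sphere, the zero entropy case of the Tits alternative conjectured by Franks and Handel.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Diff$ be the group of $C^\infty$ diffeomorphisms of the unit sphere that preserve the orientation and the normalized area $\mu$. Each of its elements has at least two fixed points. We call a subgroup a \emph{pseudo-rotation group} if no element other than the identity has more than two.

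These groups are the spherical counterpart of groups acting freely on the circle, which are abelian by a theorem of H\"older (see \cite{Ghys01}). Two kinds of examples are known. The first consists of the conjugates of subgroups of the rotation group $\Rot$. The second comes from the Anosov--Katok construction \cite{AK70, FK04}, which gives virtually abelian examples that need not be conjugate to rotations, and may be weakly mixing. To our knowledge, it has remained open whether there are any others.

The question matters for the structure of general subgroups. J.~Franks and M.~Handel conjectured in \cite{FH13} that real-analytic area preserving diffeomorphisms of a compact surface satisfy the \emph{Tits alternative}: every finitely generated group of them is virtually solvable or contains a nonabelian free group. On the sphere, they proved this for groups containing an element of infinite order and zero entropy with at least three periodic points. Pseudo-rotation groups have no such element. Among them, the finitely generated groups of bounded exponent were shown to be finite by S.~Hurtado, A.~Kocsard and F.~Rodr\'iguez-Hertz \cite{HKR20}. There is also the local rigidity theorem of D.~Dolgopyat and R.~Krikorian \cite{DK07}, which applies when the generators are already close to rotations.

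Our starting point is the work of U.~Lakatos and F.~Tal \cite{LT21}, who proved that every proper extension of the M\"obius group $\Mob$ by $C^1$ diffeomorphisms has an element of positive entropy. They first use the group to amplify a failure of conformality into a hyperbolic saddle, and then obtain entropy from trajectories that are forced to cross. We run their first step backwards. In a group without saddles, the failure of conformality cannot be amplified, and for that reason it can be conjugated away in the limit. Thus $\Mob$ appears even though our group is not assumed to contain any M\"obius transformation. This leads to a complete answer to the question above.

\begin{thma}
Let $G \subset \Diff$ be a pseudo-rotation group. Then either $G$ is $C^\infty$ conjugate to a subgroup of $\Rot$, or $G$ has an abelian subgroup of index at most two with a global fixed point.
\end{thma}

No finite generation, arithmetic condition or closeness to rotations is assumed. Combined with a crossing argument, Theorem A describes the groups in which entropy never appears. A \emph{first integral} of $G$ is a nonconstant continuous $G$-invariant function on $\US$.

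\begin{thmb}
Let $G \subset \Diff$ be a group all of whose elements have zero topological entropy. Then $G$ has a first integral, or else satisfies the conclusion of Theorem A. In particular, a subgroup of $\Diff$ with a dense orbit and no finite orbit either is smoothly conjugate to a group of rotations or contains an element of positive entropy.
\end{thmb}

For analytic maps, the first of these cases collapses.

\begin{thmc}
Let $G \subset \Diff$ be a group of real-analytic diffeomorphisms, all of zero topological entropy. Then $G$ is virtually abelian or $C^\infty$ conjugate to a dense subgroup of $\Rot$. In particular, $G$ is virtually abelian or contains a nonabelian free group.
\end{thmc}

Two comments on scope are in order. First, the new ingredient in Theorems B and C is Theorem A. Our treatment of elements with three or more fixed points rests on \cite{FH12} and follows the strategy of \cite{FH13}; we include it to have exactly the statements we need. Second, we do not prove the full conjecture of Franks and Handel. On the sphere, Theorem C reduces it to groups that contain an element of positive entropy.

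\subsection{Preliminaries}

We write $d$ for the spherical distance and $d_\infty$ for the associated uniform distance. For a diffeomorphism $g$, we let $\nrm{g}_k$ be the $C^k$ norm of $g - \id \colon \US \to \RR^3$. For $R \in \Rot$, we let $|R| = d_\infty(R,\id)$ be its angle. A \emph{saddle} is a hyperbolic fixed point. We use freely that periodic diffeomorphisms of $\US$ preserving the orientation are conjugate to rotations, and that an orientation preserving homeomorphism of the plane with a recurrent point has a fixed point (Brouwer).

Let $f$ be a homeomorphism of an open annulus, isotopic to the identity. Let $F$ be a lift to the universal cover and $T$ a generator of the deck group. A lift $D$ of an embedded open disk is \emph{free} if $F(D) \cap D = \emptyset$. It \emph{returns with index} $k$ if $F^n(D) \cap T^k(D) \neq \emptyset$ for some $n \geq 1$. We need three classical facts, due to Franks \cite{Franks88a, Franks88b}.

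\begin{enumerate}[\bfseries (F1)]
\item If $f$ has no wandering points and no fixed points, then the indices of all returns of all free disks are nonzero and have the same sign.
\item Suppose that the annulus is an essential open subset of $\RR/\ZZ \times \RR$ and that $f$ preserves a finite measure of full support. If the horizontal displacement of $F$ is bounded and has mean zero, then $f$ has a fixed point.
\item If $g \in \Diff$ has exactly two periodic points, blow them up into circles. Then each lift of the resulting map of the closed annulus has the same translation number at every point, and this number is irrational.
\end{enumerate}

We recall why (F2) follows from (F1). Without fixed points, the Birkhoff averages of the displacement cannot take both signs, so they vanish almost everywhere. Atkinson's lemma \cite{Atkinson76} then produces a return of index zero.

For a periodic $g \neq \id$, the conclusion of (F3) holds with a rational number that is not an integer. The following definition therefore makes sense.

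\begin{defi} \label{defi:angle}
If $g \neq \id$ belongs to a pseudo-rotation group, its \emph{angle} $\theta(g) \in (0,1/2]$ is the distance from its translation number to $\ZZ$. We set $\theta(\id) = 0$.
\end{defi}

The derivative of $g$ at a fixed point acts on the circle of rays with rotation number $\pm\theta(g)$, so it fixes no ray. Moreover, this derivative either has finite order or has irrational rotation number. Hence \emph{no element of a pseudo-rotation group has a saddle}.

\subsection{Paper outline}

In Section \ref{sec:saddle} we show that a finitely generated group without saddles can be conjugated, in the limit, into $\Mob$. In Section \ref{sec:fund} we compare the angle of a pseudo-rotation with its distance to the identity, in both directions. One inequality shows that the limit representation is faithful. The other converts it into uniform bounds on all derivatives, which is our Fundamental Lemma.

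Section \ref{sec:cross} deals with elements having a third fixed point. Theorems A and B are proved in Section \ref{sec:closing}, and Theorem C in Section \ref{sec:analytic}.

\section{Groups without saddles} \label{sec:saddle}

In this section $G \subset \Diff$ is generated by a finite symmetric set $S$ containing the identity, and $\ell(g)$ denotes word length. The first lemma and its proof come from \cite{HKR20}.

\begin{lemma} \label{lemma:subexp}
If no element of $G$ has a saddle, then $\max_{\ell(g) \leq n} (1+\nrm{g}_k) = e^{o(n)}$ for every $k$.
\end{lemma}

\begin{proof}
Let $L(n)$ be the maximum of $\nrm{Dg(x)}$ over $\ell(g) \leq n$ and $x \in \US$. This sequence is submultiplicative. Suppose that it grows exponentially. Then the skew product $(\omega,x) \mapsto (\sigma\omega, \omega_0(x))$ on $S^{\ZZ} \times \US$ has an ergodic measure with a positive Lyapunov exponent $\lambda$ along the fibres. Since area is preserved, the other exponent is $-\lambda$.

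Realize the shift $\sigma$ as a locally maximal horseshoe $\Lambda$ of a surface diffeomorphism $b$, with disjoint rectangles $R_s$, $s \in S$. Every $s$ is smoothly isotopic to the identity. So there is a smooth family $y \mapsto f_y$ of diffeomorphisms of $\US$, parametrized by the surface, with $f_y = s$ near $R_s$. Our measure becomes a hyperbolic measure of the diffeomorphism $(y,x) \mapsto (b(y), f_y(x))$.

Katok's closing lemma \cite{Katok80} gives hyperbolic periodic orbits in any neighbourhood of the support of such a measure. By local maximality, one of them lies over a periodic orbit in $\Lambda$. The corresponding word is an element of $G$ with a saddle, a contradiction. Thus $L(n) = e^{o(n)}$.

By the chain rule, the $k$-th derivative of a word of length $n$ is a sum of $O(n^{k-1})$ terms. Each term is a product of at most $k-1$ higher derivatives of generators and at most $2k-1$ first derivatives of subwords. This gives the bound $O(n^{k-1}L(n)^{2k-1})$.
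\end{proof}

We say that a sequence of homeomorphisms of $\US$ \emph{degenerates from $a$ to $b$} if it converges to $b$ uniformly on compact subsets of $\US \setminus \{a\}$. The inverses then degenerate from $b$ to $a$. Every sequence of $K$-quasiconformal homeomorphisms has a subsequence that either degenerates or converges uniformly to a $K$-quasiconformal homeomorphism \cite{GM87}.

The next lemma is an asymptotic version of the theorem of Sullivan and Tukia on uniformly quasiconformal groups \cite{Tukia80}. To pass from norms to ellipses we use the Binet--Legendre construction \cite{MT12}.

\begin{lemma}[The Limit Lemma] \label{lemma:limit}
Suppose that no element of $G$ has a saddle. Then there are a subgroup $G_0$ of index at most two, a homomorphism $\rho \colon G_0 \to \Mob$ and homeomorphisms $h_n$ of $\US$ such that
\[
h_n g h_n^{-1} \to \rho(g) \quad \text{uniformly, for every } g \in G_0 .
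\]
Moreover, either $\rho(G_0)$ preserves a pair of points, or $G_0 = G$ and $\rho(G) \subset \Rot$.
\end{lemma}

\begin{proof}
For $\eps > 0$, define a norm on each tangent plane by
\[
N_x(v) = \sup_{g \in G} \, e^{-\eps \ell(g)} \nrm{Dg(x)v} .
\]
By Lemma \ref{lemma:subexp}, this is a maximum over a finite set of elements that does not depend on $(x,v)$. So $N$ is continuous. Its unit balls $B_x$ satisfy
\[
e^{-\eps} B_{s(x)} \subset Ds(x) B_x \subset e^{\eps} B_{s(x)} \quad \text{for } s \in S .
\]
Consider the quadratic form $Q_x(\xi) = \int_{B_x} \xi(v)^2 \, dv$ on the cotangent plane. The inclusions show that $Ds$ distorts $Q$ by factors between $e^{-4\eps}$ and $e^{4\eps}$. Hence each generator has dilatation at most $e^{4\eps}$ in the continuous conformal structure defined by $Q$.

Take $\eps = 1/n$ and uniformize this structure by a quasiconformal homeomorphism $h_n$, using the measurable Riemann mapping theorem. For $g \in G$, the map $g_n = h_n g h_n^{-1}$ is then $e^{4\ell(g)/n}$-quasiconformal. It preserves $\nu_n = (h_n)_*\mu$, a measure with full support and no atoms. After composing $h_n$ with a M\"obius transformation, we may assume that $\nu_n$ has its centre of mass at the origin of $\RR^3$ \cite{Hersch70}.

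Pass to a subsequence along which $\nu_n \to \nu$ and, for every $g \in G$, the sequence $(g_n)$ converges or degenerates. The elements for which it converges form a subgroup $G_0$. Their limits $\rho(g)$ are $1$-quasiconformal, hence M\"obius, and they preserve $\nu$.

\begin{claim} \label{claim:atoms}
If a sequence of homeomorphisms $f_n$ degenerates from $a$ to $b$, and $f_n$ preserves a probability measure $\nu_n'$ with $\nu_n' \to \nu$, then $\nu(\{a\}) + \nu(\{b\}) \geq 1$ and $\nu$ consists of two antipodal atoms of mass $1/2$.
\end{claim}

\begin{proof}[Proof of claim]
Let $U \ni a$ and $V \ni b$ be open disks. For large $n$ we have $f_n(\US \setminus U) \subset V$, so $\nu_n'(U) + \nu_n'(V) \geq 1$. The inequality follows, and $\nu$ has an atom of mass at least $1/2$. As its centre of mass is the origin, $\nu$ has the stated form.
\end{proof}

Suppose that $\nu$ is not of this form. By the claim, $G_0 = G$ and the stabilizer of $\nu$ in $\Mob$ is compact. Composing all the $h_n$ with one more M\"obius transformation, we get $\rho(G) \subset \Rot$.

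Suppose now that $\nu$ consists of two antipodal atoms. Then $\rho(G_0)$ preserves this pair, and it remains to bound the index.

No sequence $(g_n)$ degenerates from $a$ to a point $b \neq a$. Otherwise $g_n$ would map a closed disk into its own interior, which is impossible for a map preserving $\nu_n$. If $(g_n)$ degenerates from $a$ to $a$, and $(g_n')$ from $a'$ to $a' \neq a$, then $(g_n g_n')$ degenerates from $a'$ to $a$. This has just been excluded. So all elements outside $G_0$ degenerate from one point $a$ to itself, and $a$ is an atom of $\nu$.

Let $U_\pm$ be small disjoint disks around $\pm a$, so that $\nu_n(U_\pm) \to 1/2$. Let $g, g' \notin G_0$. For large $n$, the sets $g_n'(U_-)$ and $g_n^{-1}(U_-)$ lie in $U_+$ and have measure close to $1/2$, so they intersect. Thus $g_n g_n'(U_-)$ meets $U_-$, and $(g_n g_n')$ cannot degenerate from $a$ to $a$. Hence $gg' \in G_0$, and the index is at most two.
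\end{proof}

\section{A Fundamental Lemma} \label{sec:fund}

Throughout this section $G$ is a pseudo-rotation group. We first show that no conjugacy, however wild, can bring an element much closer to the identity than its angle.

\begin{lemma} \label{lemma:lower}
For every $g \in G$ and every homeomorphism $h$ of $\US$,
\[
\theta(g) \leq 4 \, d_\infty(hgh^{-1}, \id).
\]
\end{lemma}

\begin{proof}
Assume $g \neq \id$, and write $\theta = \theta(g)$ and $f = hgh^{-1}$. Choose $m$ among $\lfloor 1/\theta \rfloor + 1$ and $\lfloor 1/\theta \rfloor + 2$ so that $g^m \neq \id$. Then $1 < m\theta \leq 2$, and $f^m$ has no fixed point in the annulus $A = \US \setminus \Fix(f)$. It suffices to show that $d_\infty(f,\id) \geq 1/(2m)$.

Suppose not. Then $f^j$ moves every point by less than $1/2$, for $0 \leq j \leq m$. Choose $x$ at distance $\pi/2$ from both fixed points, and let $B' \subset B \subset A$ be the disks of radii $1/2$ and $1$ around it. Lift them to $\tilde x \in \tilde B' \subset \tilde B$. Let $F$ be the lift of $f|_A$ with $F(\tilde B') \subset \tilde B$. By induction, $F^j(\tilde x) \in \tilde B'$ for $j \leq m$. The set $F^m(\tilde B')$ is connected and projects into $B$, so it lies in $\tilde B$.

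At recurrent points, $F$ has a constant translation number $\tau \equiv \pm\theta \pmod 1$. Choose the generator $T$ so that $\tau > 0$, hence $\tau \geq \theta$. Consider the lift $T^{-1}F^m$ of $f^m$. For this lift, $\tilde B'$ is free and returns with index $-1$. On the other hand, its translation number is $m\tau - 1 > 0$, so a small free disk around a recurrent point returns with positive index. This contradicts (F1).
\end{proof}

The opposite inequality involves the Lipschitz constant. It adapts an estimate of Avila, Fayad, Le Calvez, Xu and Zhang \cite{AFLXZ20}, which refines one of Bramham \cite{Bramham15}.

\begin{lemma} \label{lemma:upper}
There is an absolute constant $C$ such that, for every $g \in G$,
\[
\nrm{g}_0 \leq C \, (1 + \nrm{g}_1) \, \theta(g)^{1/2}.
\]
\end{lemma}

\begin{proof}
Assume $g \neq \id$. Let $D$ be a round open disk whose closure is disjoint from its image. We claim that $\mu(D) \leq \theta(g)$.

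Choose $T$ and a lift $F$ on $\US \setminus \Fix(g)$ with translation number $\theta(g)$. Small free disks around recurrent points return with positive index. By (F1), every return of a lift $\tilde D$ of $D$ has index at least $1$. Suppose that the $N$-th return of a point of $D$ happens at time $n$. Its lifted orbit then goes from $\tilde D$ to $T^k \tilde D$ with $k \geq N$, while $k = n\theta(g) + o(n)$. So no orbit visits $D$ with frequency greater than $\theta(g)$, and the claim follows from Birkhoff's theorem.

If $L$ is the Lipschitz constant of $g$ and $g(x) \neq x$, the claim applies to the disk of radius $d(x,g(x))/(2+2L)$ around $x$. This gives the inequality.
\end{proof}

\begin{cor} \label{cor:rep}
Suppose that $G$ is finitely generated and not virtually abelian. Then there is an injective homomorphism $\rho \colon G \to \Rot$, with dense image, such that
\begin{equation} \label{eq:c0}
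\nrm{g}_0 \leq C \, (1 + \nrm{g}_1) \, |\rho(g)|^{1/2} \quad \text{for every } g \in G.
\end{equation}
\end{cor}

\begin{proof}
Since $G$ has no saddles, the Limit Lemma applies. By Lemma \ref{lemma:lower}, we have $\theta(g) \leq 4 \, d_\infty(\rho(g),\id)$ on $G_0$, so $\rho$ is injective. The stabilizer of a pair of points in $\Mob$ is virtually abelian. Therefore $G_0 = G$ and $\rho(G) \subset \Rot$. A subgroup of $\Rot$ that is not virtually abelian is dense. Finally, \eqref{eq:c0} follows from Lemma \ref{lemma:upper}.
\end{proof}

We have no control on the maps $h_n$, so this does not yet give a conjugacy. To obtain one, we approximate every rotation by the image of an element of $G$ with bounded derivatives. The commutator scheme is borrowed from the Solovay--Kitaev algorithm \cite{DN06} and from Ghys \cite{Ghys93}. Iterated commutators normally lose derivatives. Here \eqref{eq:c0} restores them at each step.

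\begin{lemma}[The Fundamental Lemma] \label{lemma:fund}
If $G$ is finitely generated and not virtually abelian, then $\sup_{g \in G} \nrm{g}_r < \infty$ for every $r$.
\end{lemma}

\begin{proof}
Let $\rho$ be given by Corollary \ref{cor:rep}. Fix $r \geq 1$ and put $M(g) = 1 + \nrm{g}_{2r}$. By density, there is a finite set $\Phi \subset G$, containing $\id$, with the following property: for any unit vectors $u,v$, some $c \in \Phi$ satisfies $|\rho(c)u - v| < 1/10$.

There is a constant $K \geq 1$, depending only on $r$ and $\Phi$, such that for $f,g \in G$ and $c \in \Phi$:
\begin{gather}
\nrm{g}_r \leq K \, M(g) \, |\rho(g)|^{1/4}, \label{eq:interp} \\
M([f,g]) \leq K \max\{M(f), M(g)\} \ \text{ and } \ M(cgc^{-1}) \leq K M(g), \quad \text{if } \nrm{f}_1, \nrm{g}_1 \leq 1, \label{eq:tame} \\
\nrm{fg}_r \leq \nrm{g}_r + K \nrm{f}_r, \quad \text{if } \nrm{g}_r \leq 1. \label{eq:sum}
\end{gather}
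Indeed, \eqref{eq:interp} combines \eqref{eq:c0} with the interpolation inequality $\nrm{g}_r \leq C \nrm{g}_0^{1/2} \nrm{g}_{2r}^{1/2}$. The bounds \eqref{eq:tame} are the standard tame estimates for composition and inversion \cite{Hamilton82}; note that for area preserving maps a bound on $Df$ is also a bound on its inverse. Lastly, \eqref{eq:sum} comes from $fg - \id = (f - \id)\circ g + (g - \id)$.

\begin{claim}
There are elements $b \in G$, with $\delta = |\rho(b)| > 0$ arbitrarily small, such that $M(b) \leq \delta^{-1/16}$.
\end{claim}

\begin{proof}[Proof of claim]
By the theorem of Tits \cite{Tits72}, $G$ contains a nonabelian free group, so it has exponential growth. The group $\Rot$ can be covered by $O(t^{-3})$ balls of radius $t$. Hence there is $\kappa > 0$ such that, for large $n$, two distinct elements $g, g'$ of length at most $n$ have images at distance at most $e^{-\kappa n}$. For $b = g^{-1}g'$ we get $0 < \delta \leq e^{-\kappa n}$, whereas $M(b) = e^{o(n)}$ by Lemma \ref{lemma:subexp}.
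\end{proof}

Fix such a $b$, with $\delta$ so small that $2K^3 \leq \delta^{-1/16}$ and $\delta \leq 10^{-3}$. Define
\[
a_1 = b, \qquad a_{j+1} = [\,a_j, \, c_j b c_j^{-1}\,], \qquad t_j = |\rho(a_j)|,
\]
where $c_j \in \Phi$ is chosen so that the axis of $\rho(c_j b c_j^{-1})$ is within $1/10$ of a unit vector orthogonal to the axis of $\rho(a_j)$. Two rotations with angles $s,t$ and unit axes $u,v$ have a commutator whose angle $\varphi$ satisfies $\sin(\varphi/4) = \sin(s/2)\sin(t/2)\,|u \times v|$, when $s$ and $t$ are small. Consequently,
\begin{equation} \label{eq:scales}
\delta/2 \leq t_{j+1}/t_j \leq 2\delta, \qquad 0 < t_j \leq (2\delta)^j .
\end{equation}

\begin{claim} \label{claim:small}
For all $j \geq 1$ and $c \in \Phi$, we have $M(a_j) \leq K^j \delta^{-1/16}$ and $\nrm{c a_j c^{-1}}_r \leq \delta^{j/8}$.
\end{claim}

\begin{proof}[Proof of claim]
The first bound holds for $j=1$. Assume it for some $j$. By our choice of $\delta$,
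\[
K^{j+2} \, \delta^{-1/16} \, (2\delta)^{j/4} \leq (2K^3)^j \, \delta^{j/4 - 1/16} \leq \delta^{j/8}.
\]
So \eqref{eq:interp} and \eqref{eq:scales} give $\nrm{a_j}_r \leq 1$. Then \eqref{eq:tame} gives $M(c a_j c^{-1}) \leq K^{j+1}\delta^{-1/16}$, and \eqref{eq:interp} gives the second bound for this $j$.

In particular, the case $j = 1$ shows that $\nrm{c_j b c_j^{-1}}_1 \leq 1$ and $M(c_j b c_j^{-1}) \leq K \delta^{-1/16}$. Applying \eqref{eq:tame} to the commutator, we obtain the first bound for $j+1$.
\end{proof}

\begin{claim}
The image under $\rho$ of $\mathcal{B} = \{g \in G : \nrm{g}_r \leq 1\}$ is dense in a neighbourhood of the identity.
\end{claim}

\begin{proof}[Proof of claim]
Let $R$ be a rotation with $t_{j} < |R| \leq t_{j-1}$, and let $u$ be its oriented unit axis. Choose $c \in \Phi$ so that the oriented axis of $R' = \rho(c a_j c^{-1})$ is within $1/10$ of $-u$. Then $R'$ is at distance at most $t_j/10$ from the rotation of angle $t_j$ about $-u$. Hence $|R'R| \leq |R| - t_j/2$. By \eqref{eq:scales}, at most $4/\delta$ such steps bring the angle down to $t_j$ or below.

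Start from any $R$ with $|R| \leq t_{15}$, and do this for $j = 16, 17, \dots$ in turn. We obtain products $g$ with $\rho(g)R$ arbitrarily close to the identity. By Claim \ref{claim:small}, the norms $\nrm{\cdot}_r$ of the factors add up to at most
\[
\sum_{j \geq 16} \frac{4}{\delta} \, \delta^{j/8} \leq 8\delta \leq \frac{1}{K} .
\]
Repeated use of \eqref{eq:sum} shows that $g \in \mathcal{B}$.
\end{proof}

Since $\Rot$ is compact and $\rho(G)$ is dense, some finite union $\mathcal{B}'$ of left translates of $\mathcal{B}$ has dense image. This set is bounded in the $C^r$ norm. Given $g \in G$, choose $g_k \in \mathcal{B}'$ with $\rho(g_k) \to \rho(g)$. The maps $g^{-1}g_k$ are bounded in $C^1$, so \eqref{eq:c0} shows that $g_k \to g$ uniformly. By the Arzel\`a--Ascoli theorem, $\nrm{g}_{r-1} \leq \sup_{\mathcal{B}'} \nrm{\cdot}_r$. As $r$ was arbitrary, the lemma follows.
\end{proof}

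\section{A Crossing Lemma} \label{sec:cross}

We now turn to elements with a third fixed point. We use the following part of the structure theory of Franks and Handel.

\begin{thm}[Franks and Handel, {\cite[Theorems 1.2 and 1.4]{FH12}}]
Let $f \in \Diff$ have infinite order, zero entropy and at least three fixed points. Then there is an invariant open annulus $U \subset \US \setminus \Fix(f)$, on which $f$ is isotopic to the identity, with these properties. The rotation number is defined at every point of the annular compactification of $U$, and is continuous and nonconstant there. Each component of a level set that contains no boundary circle is invariant, and its complement has two components, one containing each boundary circle.
\end{thm}

Fix such $f$ and $U$. For each irrational value of the rotation number, other than the two boundary values, choose one component of the corresponding level set. These are uncountably many disjoint continua in $U$. Discard those of positive area, which are countably many, and call the remaining family $\mathcal{C}$.

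Each $C \in \mathcal{C}$ divides the sphere into two invariant open disks $D^-(C)$ and $D^+(C)$, labelled by the end of $U$ that they contain. The family is linearly ordered by declaring $C < C'$ when $C \cup D^-(C) \subset D^-(C')$. The function $a(C) = \mu(D^-(C))$ is strictly increasing.

Fix a lift of $f|_U$. All ergodic measures on a given $C \in \mathcal{C}$ have the same translation number $\tau(C)$. Indeed, their translation numbers are irrational and agree modulo $1$. If two of them differed, some lift would have returns of both signs, against (F1). It follows that the average displacement converges to $\tau(C)$ uniformly on $C$. Distinct members of $\mathcal{C}$ have distinct values of $\tau$.

\begin{lemma}[The Crossing Lemma] \label{lemma:cross}
Let $C < C'$ and $h \in \Diff$. Suppose that each of the disks $D^- = D^-(C)$ and $D^+ = D^+(C')$ meets both $h(D^-)$ and $h(D^+)$. Then the group generated by $f$ and $g = hfh^{-1}$ contains an element of positive entropy.
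\end{lemma}

\begin{proof}
The set $X = \US \setminus (D^- \cup D^+)$ is compact, $f$-invariant and contained in $U$. Call a smooth arc in $X \cap h(X)$ an \emph{$f$-bridge} if it joins $C$ to $C'$, and a \emph{$g$-bridge} if it joins $h(C)$ to $h(C')$. The lengths of bridges have a positive lower bound.

Choose points $p^\pm \in D^\pm \setminus U$. For a path $\gamma$ in $X$, let $w(\gamma) \in \RR$ be the number of turns it makes in the annulus $\US \setminus \{p^-,p^+\}$. For each sign, the open set $D^- \cup h(D^\pm) \cup D^+$ is connected, so it contains a smooth simple arc $\lambda^\pm$ from $p^-$ to $p^+$. Note that $\lambda^\pm \cap X \subset h(D^\pm)$.

There is $W > 0$ such that every path in $X$ with $|w| > W$ meets both $\lambda^-$ and $\lambda^+$. Such a path goes from one of the disks $h(D^\pm)$ to the other. Therefore a smooth arc in $X$ with $|w| > 3W$ contains two disjoint $g$-bridges. On the other hand, an $f$-bridge misses $\lambda^\pm$, so it has $|w| \leq W$.

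For any path $\gamma$ in $X$ from $C$ to $C'$ we have
\[
w(f^N \gamma) - w(\gamma) = N\big(\tau(C') - \tau(C)\big) + o(N),
\]
uniformly in $\gamma$. This shows first that $g$-bridges exist. It also shows that, for large $N$, the image of every $f$-bridge under $f^N$ contains two disjoint $g$-bridges.

The hypothesis is symmetric, so the same holds with $f$ and $g$ exchanged. For large $N$, the $n$-th iterate of an $f$-bridge under $g^N f^N$ thus contains $4^n$ disjoint $f$-bridges. By Yomdin's theorem \cite{Yomdin87}, the entropy of a $C^\infty$ map is at least the exponential growth rate of the length of any smooth arc. Hence $g^N f^N$ has entropy at least $\log 4$.
\end{proof}

\begin{cor} \label{cor:disks}
Let $G \subset \Diff$ have no element of positive entropy, and suppose that some $f \neq \id$ in $G$ has at least three fixed points. Then there are a subgroup $H$ of finite index and open disks $(E_t)_{t \in \QQ}$, of area less than $1/2$, such that:
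\begin{enumerate}[\bfseries (1)]
\item for $s < t$, we have $\cl{E_s} \subset E_t$, and $A_{s,t} = E_t \setminus \cl{E_s}$ is an annulus;
\item for $h \in G$, the disks $h(E_t)$ and $E_t$ are equal or disjoint;
\item $H$ preserves every $E_t$.
\end{enumerate}
\end{cor}

\begin{proof}
Having three fixed points, $f$ has infinite order, so the discussion above applies. Exchanging the ends of $U$ if necessary, we may assume that $a(C) < 1/2$ for uncountably many $C \in \mathcal{C}$. For all but countably many of these, $a(C)$ is a limit of values $a(C')$ with $C' > C$. Call such a $C$ \emph{good}.

Let $C$ be good and let $h \in G$. By the Crossing Lemma, for each $C' > C$ one of the four intersections in its statement is empty. Letting $a(C') \to a(C)$, we find that one of the four sets $D^{\pm}(C) \cap h(D^{\pm}(C))$, with independent signs, has zero area. It is not the one with two plus signs, because $\mu(D^+(C)) > 1/2$. So, up to null sets, $D^-(C)$ and its image are either disjoint or nested. If they are nested then they coincide up to a null set, because their areas are equal.

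Let $E(C)$ be the interior of the closure of $D^-(C)$. By the above, $h(E(C))$ and $E(C)$ are equal or disjoint. Since $C$ has empty interior, the complement of $E(C)$ is the closure of $D^+(C)$, so $E(C)$ is a disk. The complement of $\cl{E(C)}$ lies between $D^+(C)$ and its closure, so it is connected. For $C < C'$, it follows that $E(C') \setminus \cl{E(C)}$ is the complement of two disjoint nonseparating continua, which is an annulus.

An uncountable subset of $\RR$ contains an ordered copy of $\QQ$. We may therefore choose a good $C_*$ and an increasing family $(C_t)_{t \in \QQ}$ of good continua above it. Put $E_t = E(C_t)$ and let $H$ be the stabilizer of $E(C_*)$. The distinct images of $E(C_*)$ are disjoint and have equal area, so $H$ has finite index. If $h \in H$, then $h(E_t) \cap E_t$ contains $E(C_*)$, and so $h(E_t) = E_t$.
\end{proof}

In the situation of the corollary, we define an $H$-invariant function by
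\begin{equation} \label{eq:u}
u(x) = \inf \big( \{ t \in \QQ \cap [0,1] : x \in E_t \} \cup \{1\} \big).
\end{equation}
It is continuous, by (1) and the proof of Urysohn's lemma. It equals $0$ on $E_0$ and $1$ outside $E_1$.

\section{Conclusions} \label{sec:closing}

\subsection{Proof of Theorem A}

Suppose first that $G$ has a finitely generated subgroup $G'$ that is not virtually abelian. By the Fundamental Lemma, the closure of $G'$ in the $C^\infty$ topology is a compact group. Averaging gives a smooth $G'$-invariant Riemannian metric. By the uniformization theorem, $G'$ is smoothly conjugate into a compact subgroup of $\Mob$, and hence into $\Rot$. After conjugating all of $G$, we may assume that $G'$ is a subgroup of $\Rot$, necessarily dense.

For any $g \in G$, the same reasoning shows that the group generated by $G'$ and $g$ preserves a smooth metric. This metric is invariant under $G'$, hence under $\Rot$, so it is a multiple of the round one. Therefore $g$ is a rotation, and $G \subset \Rot$.

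Suppose now that every finitely generated subgroup is virtually abelian. If $G$ is finite, averaging and uniformization conjugate it into $\Rot$. So let $G$ be infinite. Every finite subset of $G$ then lies in a finitely generated subgroup $G'$ with more than $60$ elements. We claim that $G'$ has an invariant set of one or two points.

If $G'$ is finite, it is conjugate to a cyclic or dihedral group of rotations, and the claim is clear. If it is infinite, an abelian subgroup of finite index preserves the fixed pair of any of its nontrivial elements. So $G'$ has a finite orbit. Some nontrivial element of $G'$ fixes this orbit pointwise, and hence the orbit has at most two points.

The sets of one or two points form a compact space, and invariance under a given element is a closed condition. Hence $G$ itself preserves such a set, and a subgroup of index at most two fixes a point $p$. By the remark after Definition \ref{defi:angle}, this subgroup acts freely on the circle of rays at $p$. It is abelian by H\"older's theorem. \qed

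\subsection{Proof of Theorem B}

If $G$ is a pseudo-rotation group, Theorem A applies. Otherwise, let $H$ be given by Corollary \ref{cor:disks} and $u$ by \eqref{eq:u}. The function
\[
v = \sum_{gH \in G/H} (1 - u) \circ g^{-1}
\]
is continuous, $G$-invariant and positive on $E_0$. It vanishes outside the union of the images of $E_1$. These images are proper open subsets of the sphere, pairwise equal or disjoint, so they do not cover it. Thus $v$ is a first integral.

For the last assertion, a dense orbit rules out a first integral. The absence of finite orbits rules out the second case of Theorem A. \qed

\section{The alternative for real-analytic groups} \label{sec:analytic}

It remains to show that, for analytic maps, the invariant disks of Corollary \ref{cor:disks} force commutativity.

\begin{lemma} \label{lemma:abelian}
In Corollary \ref{cor:disks}, if $G$ consists of real-analytic diffeomorphisms, then $H$ is abelian.
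\end{lemma}

\begin{proof}
Let $k = [h_1,h_2]$ with $h_1,h_2 \in H$. Identify $A_{-1,2}$ with $\RR/\ZZ \times \RR$. The group $H$ preserves the orientation and the ends of this annulus. Lift $h_1$ and $h_2$ to its universal cover, and let $\tilde k$ be the commutator of the lifts.

For rationals $0 \leq s < t \leq 1$, the annulus $A_{s,t}$ is essential, $H$-invariant and relatively compact in $A_{-1,2}$. The mean horizontal displacement over $A_{s,t}$ is a homomorphism on the group of lifts, so it vanishes on $\tilde k$. By (F2), $k$ has a fixed point in every $A_{s,t}$.

Suppose that $k \neq \id$. Then $\Fix(k)$ is a proper compact analytic set, so it has empty interior and finitely many components $Z$. Each $u(Z)$ is a point or a closed interval. Choose rationals $0 < s < t < 1$ such that $[s,t]$ contains no endpoint of any $u(Z)$.

We have $s \leq u \leq t$ on $A_{s,t}$. So if $Z$ meets $A_{s,t}$, then $u$ takes on $Z$ both a value less than $s$ and a value greater than $t$. Such a $Z$ meets $E_s$ and $\US \setminus E_t$, and at least one such $Z$ exists. The complement of $A_{s,t} \setminus \Fix(k)$ in the sphere is the union of $\cl{E_s}$, of $\US \setminus E_t$ and of these components. It is therefore connected, and every component of the nonempty open set $A_{s,t} \setminus \Fix(k)$ is a disk.

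By a theorem of Brown and Kister \cite{BK84}, an orientation preserving homeomorphism of a connected manifold preserves each component of the complement of its fixed set. Thus $k$ preserves one of these disks. It has recurrent points there, because it preserves area. By Brouwer's theorem it has a fixed point in the disk, which is absurd. Hence $k = \id$.
\end{proof}

\subsection{Proof of Theorem C}

If some nontrivial element of $G$ has at least three fixed points, then $G$ is virtually abelian by Corollary \ref{cor:disks} and Lemma \ref{lemma:abelian}. Otherwise $G$ is a pseudo-rotation group. By Theorem A, it is virtually abelian or smoothly conjugate to a subgroup of $\Rot$. A subgroup of $\Rot$ that is not virtually abelian is dense, and it contains a nonabelian free group by \cite{Tits72}. \qed

\end{document}
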